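# Sparse horocycle orbits: equidistribution up to exponent 4/3, and density beyond $n^{2-\delta}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every lattice in $\mathrm{PSL}_2(\mathbb R)$, cocompact or not, every non-periodic horocycle orbit equidistributes along the times $n^c$ when $1<c<4/3$. The previous range was $c<14/13$, for cocompact lattices. The main tool is an $L^6$ bound for sums of horocycle translates, deduced from cone decoupling. For non-cocompact lattices we also extend the density theorem of Kanigowski and Radziwiłł from the times $n^{2-\delta}$ to times of size $n^{2-o(1)}$. For well-approximable points we reach squares and higher powers.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb R)$, let $\Gamma<G$ be a lattice, and let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$. Put
$$
h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
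a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
$$
Let $U,A,V$ denote differentiation along the right actions of $h_s,a_{e^s},v_s$. Write $\|f\|_{C^1}$ for the largest of the sup norms of $f,Uf,Af,Vf$.

### Previous results

Shah and Margulis conjectured that non-periodic horocycle orbits remain equidistributed when sampled at polynomial times such as $n^c$.

For compact $X$, Venkatesh [V] proved this for $c$ close to $1$, in a range depending on the spectral gap. Tanis and Vishe [TV] obtained $c<1+1/26$. Flaminio, Forni and Tanis [FFT] obtained $c<1+1/13$, which is to my knowledge the best previous range. (It is quoted as $1+1/12$ in [KR] and [A].) For non-compact $X$ and $c$ sufficiently close to $1$, Zheng [Z1] treated Diophantine points and Streck [S] treated all non-periodic points.

More is known about density when $X$ is not compact. After work of Zheng [Z2] for $c$ near $1$, Kanigowski and Radziwiłł [KR] proved that $\{xh_{n^{2-\delta}}\}$ is dense for every non-periodic $x$ and every $\delta\in(0,1)$. Andritsch [A] proved an analogue for $\mathrm{SL}_2(\mathbb R)^2$. The method of these two papers gives neither equidistribution nor any result for compact quotients.

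### New results

The first theorem upgrades the density in [KR] to equidistribution for all $\delta\in(2/3,1)$, and removes the non-compactness hypothesis in that range.

**Theorem 1.** *Let $\Gamma$ be any lattice and let $1<c<4/3$. For all $x\in X$, $N\ge1$ and $f\in C^1(X)$,*
$$
\Big|\sum_{1\le n\le N}f(xh_{n^c})-\int_0^N f(xh_{u^c})\,du\Big|\ll_{\Gamma,c}\|f\|_{C^1}\,N^{1-(4-3c)/64}.
$$
*Consequently $(xh_{n^c})_{n\ge1}$ is equidistributed with respect to $\mu$ for every non-periodic $x$, and hence for every $x$ if $X$ is compact.*

The second theorem contains the density theorem of [KR] and allows sparser times. Call a function $t$ *regular of order $c>0$* if it is holomorphic and zero-free in a sector $\{|z|>z_0,\ |\arg z|<\theta_0\}$, is positive on the real axis, and satisfies $zt'(z)/t(z)\to c$ as $z\to\infty$ in the sector.

If $X$ is not compact, conjugate $\Gamma$ so that $\infty$ is a cusp with stabilizer $\{h_k:k\in\mathbb Z\}$. For $x=\Gamma g$, let $\mathcal V_x$ be the set of pairs $(p,q)$ of positive reals such that $\pm(p,-q)$ is the bottom row of an element of $\Gamma g$. Define
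$$
\omega(x)=\sup\{\omega:\ p\le q^{1-\omega}\text{ has solutions }(p,q)\in\mathcal V_x\text{ with arbitrarily large }q\}.
$$
Lemma 6 shows that $\omega(x)\ge2$ for every non-periodic $x$.

**Theorem 2.** *Let $X$ be non-compact, let $x$ be non-periodic, and let $t$ be regular of order $c$. Then $\{xh_{t(n)}:n>z_0\}$ is dense in $X$ if either*

*(a) $\log\big(u^2/t(u)\big)/(\log u)^{2/3}\to+\infty$ as $u\to+\infty$, or*

*(b) $c<\omega(x)$.*

By (a), every non-periodic orbit is dense at the times $n^2\exp(-(\log n)^\theta)$, for any $\theta\in(2/3,1)$.

To illustrate (b), take $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $\alpha=g\cdot\infty$. Then $\omega(\Gamma g)$ is the exponent of rational approximation to $\alpha$ from below. So the orbit is dense along the squares if $\alpha=\sum_k10^{-3^k}$, and along every power $n^c$ if $\alpha=\sum_k 10^{-k!}$.

I do not prove equidistribution for $c\ge4/3$, or density along $n^2$ for every non-periodic point.

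Theorem 1 rests on the following estimate. Call a bounded continuous function $f$ on $X$ *localized* if, for every $z\in X$, the distributional Fourier transform of $t\mapsto f(zh_t)$ is supported in $[1/2,2]$. Frequencies refer to $e(t)=e^{2\pi it}$.

**Theorem 3.** *Let $f$ be localized with $\|f\|_{C^1}\le1$. Let $\mathcal T$ be a $1$-separated subset of an interval of length $\ell\ge1$. For all complex $c_t$ and all $\varepsilon>0$,*
$$
\Big\|\sum_{t\in\mathcal T}c_tf(\,\cdot\,h_t)\Big\|_{L^6(\mu)}\ll_\varepsilon\ell^\varepsilon\Big(\sum_{t\in\mathcal T}|c_t|^2\Big)^{1/2}.
$$

### Sources of the ideas

Theorem 3 is deduced from the Bourgain–Demeter decoupling theorem [BD]. The induction on scales is in the spirit of Pramanik–Seeger [PS] and Beltran–Hickman–Sogge [BHS]. Approximating $n^c$ by arithmetic progressions comes from [V], and thickened orbit segments appear in [FFT]. Approximation by closed horocycles is used in [SU], [Z2] and [KR]. The proof of Theorem 2 follows the strategy of [KR], with an exact formula in place of their shrinking-target argument and Vinogradov's estimate in place of Weyl's.

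## 2. Preliminaries

We have $a_yh_t=h_{yt}a_y$ and $v_ra_y=a_yv_{yr}$. If $g$ has bottom row $(p,q)$ and $j=pt+q\neq0$, then
$$
gh_t=h_{g\cdot t}\,a_{j^{-2}}\,v_{p/j}.\tag{1}
$$
Here $g\cdot t$ is the Möbius action, and its derivative in $t$ is $j^{-2}$. In particular,
$$
h_sa_yv_r\,h_t=h_{s+yt/(1+rt)}\;a_{y/(1+rt)^2}\;v_{r/(1+rt)}.\tag{2}
$$
The coordinates $(s,y,r)$ of $h_sa_yv_r$ are unique. In these coordinates Haar measure, normalized to induce $\mu$, is a constant multiple of $y^{-2}ds\,dy\,dr$.

We use four known results.

**Equidistribution** ([F], [DS]). If $x$ is non-periodic and $f\in C_c(X)$, then $T^{-1}\int_0^Tf(xh_t)\,dt\to\int f\,d\mu$.

**Cone decoupling** ([BD, Theorem 1.2]). For integers $0\le i<R$, let $\Theta_i\subset\mathbb R^3$ be the $R^{-2}$-neighbourhood of
$$
\{\xi(1,\theta,\theta^2):\ 1/2\le\xi\le2,\ i/R\le\theta\le(i+1)/R\}.
$$
If $F_i\in L^6(\mathbb R^3)$ has Fourier support in $\Theta_i$, then
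$$
\Big\|\sum_iF_i\Big\|_6\le C_\varepsilon R^\varepsilon\Big(\sum_i\|F_i\|_6^2\Big)^{1/2}.\tag{3}
$$
This is the usual statement for the circular cone, after a linear change of variables.

**Van der Corput's estimates** ([T, Theorems 5.9, 5.11, 5.13]). Let $r\ge2$. Suppose $\varphi$ is real and smooth, and $\Delta\le|\varphi^{(r)}|\le B\Delta$ on an interval $I$ of length $|I|\ge1$. Then
$$
\sum_{n\in I}e(\varphi(n))\ll_r B^{4/2^r}|I|\,\Delta^{1/(2^r-2)}+|I|^{1-4/2^r}\Delta^{-1/(2^r-2)}.\tag{4}
$$

**Vinogradov's estimate** ([IK, Theorem 8.25]; see also [MRSTT, Lemma 4.1]). Suppose $\varphi$ is real and smooth, and
$$
4^{-r}F\le\frac{u^r}{r!}|\varphi^{(r)}(u)|\le4^rF\qquad(M\le u\le2M,\ r\ge1).\tag{5}
$$
If $F\ge M^4$ and $(\log M)^3/(\log F)^2$ is sufficiently large, then for every interval $I\subset[M,2M]$,
$$
\sum_{n\in I}e(\varphi(n))\ll M\exp\big(-2^{-18}(\log M)^3/(\log F)^2\big).\tag{6}
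$$

We also need a standard fact about cusps.

**Lemma 4.** *Let $\mathcal C\subset G$ be compact. For every $g\in G$, the set $\Gamma\cap g\mathcal Cg^{-1}$ either has $O_{\Gamma,\mathcal C}(1)$ elements or lies in the stabilizer of a single cusp.*

*Proof.* Elements of this set move $g\cdot i\in\mathbb H$ a distance at most $d=d(\mathcal C)$. Fix a $\Gamma$-invariant family of disjoint horoballs at the cusps, with cocompact complement. The family is empty if $X$ is compact.

If $g\cdot i$ lies at depth greater than $d$ in one of these horoballs, then all our elements preserve that horoball. Otherwise $g\in\Gamma\mathcal K$ for a fixed compact set $\mathcal K$, and there are at most $|\Gamma\cap\mathcal K\mathcal C\mathcal K^{-1}|$ elements. ∎

## 3. Proof of Theorem 3

Fix $f$. For $\ell>0$, let $D(\ell)$ be the least constant such that
$$
\Phi(z)=\sum_{t\in\mathcal T}c_tf(zh_t)\quad\text{satisfies}\quad\|\Phi\|_6\le D(\ell)\|c\|_2
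$$
for all $1$-separated $\mathcal T\subset[0,\ell)$ and all coefficients. Since $\mu$ is invariant, the same constant works for every translate of $[0,\ell)$. By Cauchy–Schwarz, $D(\ell)\le(\ell+1)^{1/2}$.

Let $\ell\ge1$. For $w=(w_0,w_1,w_2)\in\mathbb R^3$ put
$$
g_w=h_{w_0}\,a_{\exp(w_1/\ell)}\,v_{-w_2/\ell^2}.
$$
For $t\in[0,\ell)$ and $\theta=t/\ell$, we claim that
$$
f(zg_wh_t)=f\big(zh_{t+w_0+w_1\theta+w_2\theta^2}\big)+O\big((1+|w|)^2/\ell\big).\tag{7}
$$
If $|w|>\ell/2$, this is trivial because $|f|\le1$. If $|w|\le\ell/2$, then (2) gives $g_wh_t=h_sa_yv_r$ with $|\log y|+|r|\ll|w|/\ell$ and
$$
s=w_0+\frac{e^{w_1/\ell}\,\theta\ell}{1-w_2\theta/\ell}=t+w_0+w_1\theta+w_2\theta^2+O(|w|^2/\ell).
$$
This proves (7).

Fix an integer $R=R(\varepsilon)\ge2$ with $C_\varepsilon\le R^\varepsilon$. Fix a Schwartz function $\zeta$ on $\mathbb R^3$ with $\|\zeta\|_6=1$ and Fourier support in the open ball of radius $R^{-2}$ about $0$. Let $\mathcal T_i=\mathcal T\cap[i\ell/R,(i+1)\ell/R)$, and let $\Phi_i$ be the corresponding part of $\Phi$. Define
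$$
F_i(z,w)=\zeta(w)\sum_{t\in\mathcal T_i}c_t\,f\big(zh_{t+w_0+w_1(t/\ell)+w_2(t/\ell)^2}\big).
$$

Since $f$ is localized, the summand indexed by $t=\theta\ell$ has Fourier support, as a function of $w$, in the segment $\{\xi(1,\theta,\theta^2):1/2\le\xi\le2\}$. Hence $F_i(z,\cdot)$ has Fourier support in $\Theta_i$.

Write $\|\cdot\|_*$ for the norm of $L^6(X\times\mathbb R^3)$. Apply (3) for each $z$, and then Minkowski's inequality in $L^3(X)$. This gives
$$
\Big\|\sum_iF_i\Big\|_*\le R^{2\varepsilon}\Big(\sum_i\|F_i\|_*^2\Big)^{1/2}.\tag{8}
$$
By (7) and the rapid decay of $\zeta$,
$$
\sum_i\big\|F_i-\zeta(w)\Phi_i(zg_w)\big\|_*\ll_\varepsilon\ell^{-1}\sum_{t\in\mathcal T}|c_t|\ll\|c\|_2.
$$
Invariance of $\mu$ gives $\|\zeta(w)\Phi_i(zg_w)\|_*=\|\Phi_i\|_6$, and likewise for $\Phi$. So (8) implies
$$
\|\Phi\|_6\le R^{2\varepsilon}\Big(\sum_i\|\Phi_i\|_6^2\Big)^{1/2}+O_\varepsilon(\|c\|_2).
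$$
Therefore $D(\ell)\le R^{2\varepsilon}D(\ell/R)+O_\varepsilon(1)$ for all $\ell\ge1$. Iterating until the length is less than $1$ gives $D(\ell)\ll_\varepsilon\ell^{2\varepsilon}$. ∎

## 4. Sparse sums of localized functions

**Proposition 5.** *Fix $1<c<2$ and $0<\eta\le1/32$. Let $N\ge1$ and put*
$$
\delta=N^{-\eta},\qquad\delta\le K\le N^{1/3},\qquad\lambda=KN,\qquad t(u)=\lambda(u/N)^c.
$$
*If $f$ is localized and $\|f\|_{C^1}\le1$, then for every $x\in X$,*
$$
\Big|\sum_{N<n\le2N}f(xh_{t(n)})\Big|\ll_{\Gamma,c,\eta}\delta N+\delta^{-4}N(K^3/N)^{1/6}.
$$

*Proof.* We may assume that $N$ is large. Note that $\lambda\ge\delta N\ge\delta^{-2}$. On $[N,2N]$ we have
$$
\lambda\le t\le4\lambda,\qquad K\le t'\ll K,\qquad t''\asymp K/N.
$$
Write $x=\Gamma g$. Partition $(N,2N]$ into $O(\delta^{-2})$ intervals $J$, called blocks, each of length $|J|\asymp\delta^2N$. Put $S_J=\sum_{n\in J}f(xh_{t(n)})$. It suffices to prove
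$$
|S_J|\ll\delta|J|+\delta^{-2}N(K^3/N)^{1/6}\tag{9}
$$
for all blocks outside a family of total length $O(\delta N)$.

**Step 1: thickening the points.** Fix a block $J$ and a point $u_0\in J$. For integers $n\in J$ put
$$
L=t'(u_0),\qquad b_n=t'(n)/L=1+O(\delta^2),\qquad g_n=h_{t(n)}a_{b_n}.
$$
Let
$$
\mathcal B=\{h_sa_yv_r:\ |s|\le\delta/10,\ |\log y|\le\lambda^{-1/2},\ |r|\le\lambda^{-1}\}.
$$
Its Haar measure is $|\mathcal B|\asymp\delta\lambda^{-3/2}$. For $\beta=h_sa_yv_r\in\mathcal B$,
$$
g_n\beta=h_{t(n)+b_ns}\,a_{b_ny}\,v_r.\tag{10}
$$
Since $t(n+1)-t(n)\ge\delta$, the sets $g_n\mathcal B$ are pairwise disjoint. By (10), they all lie in $a_\lambda\mathcal C_0a_\lambda^{-1}$, where
$$
\mathcal C_0=\{h_sa_yv_r:\ |s|\le5,\ |\log y|\le1,\ |r|\le1\}.
$$

Let $\mathfrak m_J$ be the largest size of a fibre of the map $(n,\beta)\mapsto xg_n\beta$ on $(J\cap\mathbb Z)\times\mathcal B$. If $(n,\beta)$ and $(n',\beta')$ lie in the same fibre, then
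$$
\gamma gg_n\beta=gg_{n'}\beta'\tag{11}
$$
for some $\gamma$ in the set
$$
\Sigma=\Gamma\cap(ga_\lambda)\,\mathcal C_0\mathcal C_0^{-1}(ga_\lambda)^{-1}.
$$
This set does not depend on $J$. Given $(n,\beta)$, the element $\gamma$ determines $(n',\beta')$, by disjointness.

**Step 2: (9) holds if $\mathfrak m_J\ll\delta^{-1}$.** Put
$$
M=\lfloor\delta\sqrt{N/K}\rfloor,\qquad\Phi(z)=\frac1M\sum_{m=1}^Mf(zh_{Lm}).
$$
Our hypotheses give $M\asymp\delta\sqrt{N/K}$ and $M\le\sqrt{\delta N}\le\delta^3N$.

Split $m$ into residue classes modulo $\lceil1/\delta\rceil$. In each class the times $Lm$ are $1$-separated and lie in an interval of length $O(N)$. Theorem 3 with $\varepsilon=\eta/2$ gives
$$
\|\Phi\|_6\ll N^{\eta/2}\delta^{-1/2}M^{-1/2}=\delta^{-1}M^{-1/2}.\tag{12}
$$

For $1\le m\le M$ we have $Lm\ll\delta\sqrt\lambda$. So (2) gives, for all $\beta\in\mathcal B$,
$$
\beta h_{Lm}=h_{Lm+O(\delta)}\,a_{1+O(\delta)}\,v_{O(\delta)}.
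$$
By Taylor's theorem,
$$
t(n)+b_nLm=t(n+m)+O(KM^2/N)=t(n+m)+O(\delta^2).
$$
It follows that
$$
\Phi(xg_n\beta)=\frac1M\sum_{m=1}^Mf(xh_{t(n+m)})+O(\delta).
$$
Sum this over $n\in J$ and average over $\beta$. Shifting $n$ by $m$ changes $S_J$ by $O(M)=O(\delta|J|)$. Therefore
$$
S_J=\sum_{n\in J}\frac1{|\mathcal B|}\int_{\mathcal B}\Phi(xg_n\beta)\,d\beta+O(\delta|J|).
$$
By Hölder's inequality, the main term is
$$
\ll N^{5/6}\big(\mathfrak m_J\,|\mathcal B|^{-1}\,\|\Phi\|_6^6\big)^{1/6}.
$$
By (12), the quantity in parentheses is
$$
\ll\delta^{-1}\cdot\delta^{-1}(KN)^{3/2}\cdot\delta^{-9}(K/N)^{3/2}=\delta^{-11}K^3.
$$
This proves (9) for such blocks.

Now apply Lemma 4 to $\Sigma$. If $|\Sigma|\ll1$, then $\mathfrak m_J\ll1$ for every block and we are done. This settles the case of compact $X$.

**Step 3: the cuspidal case.** Otherwise $\Sigma$ lies in the stabilizer of a cusp. Replacing $(\Gamma,g)$ by $(\sigma\Gamma\sigma^{-1},\sigma g)$ gives an isomorphic $G$-space. So we may assume
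$$
\Sigma\subset\{h_k:k\in\mathbb Z\}\subset\Gamma.
$$
Let $(p,q)$ be the bottom row of $g$. Put $j(u)=pt(u)+q$ and $\varphi(u)=g\cdot t(u)$. Then
$$
\varphi'(u)=\frac{t'(u)}{j(u)^2},\qquad
\frac{\varphi''(u)}{\varphi'(u)}=\frac{(c-1)q-(c+1)p\,t(u)}{u\,j(u)}.
$$

Let $\Lambda=|p|\lambda+|q|$. Consider the set of $u\in[N,2N]$ where
$$
|j(u)|\le\delta\Lambda\qquad\text{or}\qquad|(c-1)q-(c+1)p\,t(u)|\le\delta\Lambda.
$$
If $|p|\lambda$ is less than a sufficiently small constant times $|q|$, this set is empty. Otherwise the two functions inside the absolute values are monotone, with derivatives of size $\gg\Lambda/N$. So the set consists of at most two intervals of length $O(\delta N)$. Discard the blocks that meet it.

On a remaining block $J$, put $R=j(u_0)^2$. Throughout $J$ we have
$$
\Big|\frac pj\Big|\le\frac1{\delta\lambda},\qquad
j^2=R(1+O(\delta)),\qquad
\frac\delta N\ll\Big|\frac{\varphi''}{\varphi'}\Big|\ll\frac1{\delta N}.\tag{13}
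$$
The middle estimate follows from $|j'/j|\ll1/(\delta N)$. In particular, $\varphi'\asymp K/R$.

*Suppose $R\ge\sqrt\lambda$.* By (1), (10) and (13), the element $gg_n\beta$ has $h$-coordinate $\varphi(n)+O(1/R)$ and $a$-coordinate
$$
L^{-1}\varphi'(n)\big(1+O(\lambda^{-1/2})\big).
$$
Let (11) hold with $\gamma=h_k$. Comparing $a$-coordinates gives
$$
|\log\varphi'(n)-\log\varphi'(n')|\ll\lambda^{-1/2}.
$$
By (13), $\varphi''/\varphi'$ has constant sign on $J$ and size $\gg\delta/N$. Hence $|n-n'|\ll N/(\delta\sqrt\lambda)$. Comparing $h$-coordinates now gives
$$
|k|\ll1+\frac KR\cdot\frac N{\delta\sqrt\lambda}\ll\delta^{-1}.
$$
Thus $\mathfrak m_J\ll\delta^{-1}$, and Step 2 applies.

*Suppose $R<\sqrt\lambda$.* By (1) and (13), $f(xh_{t(n)})=F(\varphi(n))+O(\delta)$ for $n\in J$, where
$$
F(s)=f(\Gamma h_sa_{1/R})=f(\Gamma a_{1/R}h_{Rs}).
$$
The function $F$ has period $1$. Since $f$ is localized,
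$$
F(s)=\sum_{R/2\le k\le2R}\widehat F(k)e(ks).
$$
Parseval and Cauchy–Schwarz give $\sum_k|\widehat F(k)|\le\sqrt{2R}\ll\lambda^{1/4}$.

For each $k$ in this sum, (13) gives $\delta K/N\ll|k\varphi''|\ll K/(\delta N)$. By (4) with $r=2$, and since $K\ge\delta$,
$$
\sum_{n\in J}e(k\varphi(n))\ll\delta^{-2}|J|\Big(\frac{\delta K}N\Big)^{1/2}+\Big(\frac N{\delta K}\Big)^{1/2}\ll\delta^{-3/2}\lambda^{1/2}.
$$
Hence $|S_J|\ll\delta|J|+\delta^{-3/2}\lambda^{3/4}$. Finally,
$$
\lambda^{3/4}=N(K^3/N)^{1/4}\le N(K^3/N)^{1/6},
$$
so (9) holds in this case too. ∎

## 5. Proof of Theorem 1

We may assume that $f$ is real and $\|f\|_{C^1}\le1$. Put $\eta=(4-3c)/32$ and $\delta=N^{-\eta}$. By dyadic decomposition it suffices to show, for large real $N$, that
$$
\sum_{N<n\le2N}f(xh_{n^c})=\int_N^{2N}f(xh_{u^c})\,du+O(\delta^{1/2}N).\tag{14}
$$

**Frequency decomposition.** Let $\chi$ be a smooth, real, even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define Schwartz functions $\phi,\psi$ by
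$$
\widehat\phi=\chi,\qquad\widehat\psi(\tau)=\big(\chi(\tau)-\chi(2\tau)\big)\mathbf 1_{\tau>0}.
$$
For $\xi>0$ put
$$
Q_\xi f(z)=\int\phi(s)f(zh_{s/\xi})\,ds,\qquad f_\xi(z)=\int\psi(-s)f(zh_sa_\xi)\,ds.
$$
Along each horocycle, $f_\xi$ is a convolution with $\psi$, so it is localized. Directly from the definitions,
$$
Q_\xi f(z)-Q_{\xi/2}f(z)=2\operatorname{Re}f_\xi(za_{1/\xi}),
$$
$$
\|f-Q_\xi f\|_\infty\ll\xi^{-1},\qquad\|UQ_\xi f\|_\infty\ll\xi.
$$

We claim that
$$
\|f_\xi\|_{C^1}\ll1+\xi.\tag{15}
$$
Let $F(z)=f(za_\xi)$, so that $|F|,|AF|\le1$ and $|VF|\le\xi$. By (2), applying $U$, $A$, $V$ to $z\mapsto F(zh_s)$ gives, respectively,
$$
UF,\qquad sUF+AF,\qquad-s^2UF-2sAF+VF,
$$
each evaluated at $zh_s$. Since $(UF)(zh_s)=\frac d{ds}F(zh_s)$, the terms containing $UF$ can be integrated by parts against the Schwartz weight. This proves (15).

Let $\xi_i=2^i\delta N^{1-c}$, and choose $I$ with $\delta^{-1/2}\le\xi_I<2\delta^{-1/2}$. Then
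$$
f(xh_t)=Q_{\xi_0}f(xh_t)+2\operatorname{Re}\sum_{i=1}^If_{\xi_i}\big(xa_{1/\xi_i}h_{\xi_it}\big)+O(\delta^{1/2}).\tag{16}
$$

**The localized terms.** We have $\xi_in^c=KN(n/N)^c$ with $K=\xi_iN^{c-1}\ge\delta$. Since $N^{3c-4}=\delta^{32}$,
$$
K^3/N\le8\delta^{-3/2}\delta^{32}\le\delta^{30}.
$$
Apply Proposition 5 at the point $xa_{1/\xi_i}$, together with (15). The sum over $N<n\le2N$ of the $i$-th term of (16), at $t=n^c$, is $O((1+\xi_i)\delta N)$. Summing over $i$ gives
$$
O\big((\log N+\delta^{-1/2})\,\delta N\big)=O(\delta^{1/2}N).
$$

**The low-frequency term.** The function $u\mapsto Q_{\xi_0}f(xh_{u^c})$ has derivative $O(\delta)$ on $[N,2N]$. So its sum and its integral over this range differ by $O(\delta N)$.

Substituting $t=u^c$ turns $du$ into $W(t)\,dt$, where
$$
W(t)=c^{-1}t^{1/c-1}\mathbf 1_{[N^c,(2N)^c]}(t).
$$
This weight has total variation $O(N^{1-c})$. Translating it by $s/\xi_0$ therefore changes it by $O(|s|/\delta)$ in $L^1$. Since $\int\phi=1$, we obtain
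$$
\int_N^{2N}(Q_{\xi_0}f-f)(xh_{u^c})\,du\ll\delta^{-1}\ll\delta N.
$$
This proves (14), and hence the estimate in Theorem 1.

**Equidistribution.** Let $x$ be non-periodic and let $f\in C^1_c(X)$. By [F] and [DS],
$$
E(T)=\int_0^T\Big(f(xh_t)-\int f\,d\mu\Big)dt=o(T).
$$
Also $E(T)=O(T)$ near $0$. Integration by parts gives
$$
\int_0^Nf(xh_{u^c})\,du-N\int f\,d\mu=\frac1c\int_0^{N^c}t^{1/c-1}\,dE(t)=o(N).
$$
So $N^{-1}\sum_{n\le N}f(xh_{n^c})\to\int f\,d\mu$. Uniform approximation extends this to all $f\in C_c(X)$. ∎

## 6. Proof of Theorem 2

In this section $\infty$ is a cusp with stabilizer $\{h_k:k\in\mathbb Z\}$. Since $\Gamma$ is a lattice, $\Gamma\cdot\infty$ is dense in $\mathbb R\cup\{\infty\}$.

**Lemma 6.** *If $x$ is non-periodic, there is a sequence $(p,q)\in\mathcal V_x$ with $q\to\infty$ and $pq\asymp1$.*

*Proof.* Write $x=\Gamma g$. If $xa_T$ left every compact set as $T\to\infty$, then $g\cdot\infty$ would be a cusp and $x$ would be periodic. So there are $T_i\to\infty$, $\gamma_i\in\Gamma$ and $g'\in G$ with $\gamma_iga_{T_i}\to g'$.

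By density of $\Gamma\cdot\infty$, we may multiply on the left by a fixed element of $\Gamma$ and assume $0<(g')^{-1}\cdot\infty<\infty$. Then $g'$ has bottom row $\pm(p',-q')$ with $p',q'>0$. The bottom row of $\gamma_ig$ is therefore
$$
\pm\big((p'+o(1))T_i^{-1/2},\ -(q'+o(1))T_i^{1/2}\big).\qquad∎
$$

**Lemma 7.** *Consider a sequence of phases $\varphi$ satisfying (5), with $M,F\to\infty$ and $(\log M)^3/(\log F)^2\to\infty$. For fixed $0<\varepsilon<1$,*
$$
\sum_{M<m\le(1+\varepsilon)M}e(\varphi(m))=o(M).
$$

*Proof.* If $F\ge M^4$, use (6). If $F\le M^{3/2}$, then (4) with $r=2$ gives $O(F^{1/2}+MF^{-1/2})=o(M)$.

Otherwise choose $r\in\{3,4,5\}$ with $M^{-3/2}\le FM^{-r}\le M^{-1/2}$. Both terms of (4) then save a power of $M$, because $4/2^r>\tfrac32/(2^r-2)$. ∎

We now prove the theorem. All limits below are taken along a sequence $(p,q)\in\mathcal V_x$ with $p\to0$ and $q\to\infty$.

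**Step 1: choice of the sequence.** Regularity implies that $t$ is eventually increasing and that $t(u)=u^{c+o(1)}$. Define $\nu\to\infty$ and $H$ by
$$
t(\nu)=\frac qp,\qquad H=\frac1{p\,t'(\nu)}\sim\frac\nu{cq}.
$$
In particular $H=o(\nu)$, and $\log(1/p)\le\log t(\nu)\ll\log\nu$. We claim that the sequence can be chosen so that
$$
\frac{\log H}{(\log(1/p))^{2/3}}\to+\infty.\tag{17}
$$

In case (a), use Lemma 6. Then $q\asymp t(\nu)^{1/2}$, so $\log H=\frac12\log(\nu^2/t(\nu))+O(1)$. This gives (17).

In case (b), fix $\omega$ with $\max(1,c)<\omega<\omega(x)$, and take a sequence with $p\le q^{1-\omega}$. Then $q^\omega\le t(\nu)$, so $H\ge\nu^{1-c/\omega-o(1)}$. This again gives (17).

**Step 2: a formula for the orbit.** Choose a representative $g$ of $x$ with bottom row $(p,-q)$. Put
$$
j(z)=p\big(t(z)-t(\nu)\big),\qquad\varphi(z)=\frac1{p\,j(z)}.
$$
Since $\det g=1$, we have $g\cdot t(n)=g\cdot\infty-\varphi(n)$. So (1) gives
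$$
xh_{t(n)}=\Gamma\,h_{g\cdot\infty-\varphi(n)}\;a_{j(n)^{-2}}\;v_{p/j(n)}.\tag{18}
$$

By regularity, $t(\nu w)/t(\nu)\to w^c$ uniformly on a small fixed disc $|w-1|\le r_0$. By the maximum principle, the holomorphic functions
$$
\frac{t(\nu w)-t(\nu)}{\nu t'(\nu)(w-1)}
$$
converge uniformly on this disc to $(w^c-1)/(c(w-1))$. They equal $1$ at $w=1$, and the limit has no zeros if $r_0$ is small. Taking reciprocals gives
$$
\frac1{j(z)}=H\Big(\frac1{z-\nu}+\frac{B_\nu(z)}\nu\Big),\tag{19}
$$
where $B_\nu$ is holomorphic and uniformly bounded on $|z-\nu|\le r_0\nu$.

**Step 3: entering a given open set.** Let $\mathcal O\subset X$ be open and non-empty. The points $\Gamma h_sa_y$ are dense in $X$. Indeed, their lifts are exactly the $g'$ with $g'\cdot\infty\in\Gamma\cdot\infty$, and the map $g'\mapsto g'\cdot\infty$ is open.

Hence there are an open arc $S\subset\mathbb R/\mathbb Z$ and numbers $\rho>0$ and $0<\varepsilon<1/4$ such that
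$$
\Gamma h_sa_{j^{-2}}v_r\in\mathcal O\quad\text{whenever}\quad s\in S,\quad|j/\rho-1|<2\varepsilon,\quad|r|<\varepsilon.
$$
Put $M=\rho H$ and $n_0=\lfloor\nu\rfloor$. Consider the integers $n=n_0+m$ with $M<m\le(1+\varepsilon)M$.

Since $H\to\infty$ and $H=o(\nu)$, (19) gives $j(n)=(1+o(1))\,m/H$. So eventually all these $n$ satisfy $|j(n)/\rho-1|<2\varepsilon$ and $|p/j(n)|<\varepsilon$. By (18), it remains to show that the numbers $\varphi(n_0+m)$ become equidistributed modulo $1$.

Fix an integer $k\ge1$. Put $F=k/(\rho p)$ and $\theta=\nu-n_0\in[0,1)$. By (19) and Cauchy's estimates, for $M\le u\le2M$ and all $r\ge1$,
$$
\frac{u^r}{r!}\big|k\varphi^{(r)}(n_0+u)\big|
=F\,\frac Mu\left|\Big(\frac u{u-\theta}\Big)^{r+1}+O\Big(\Big(\frac{2u}{r_0\nu}\Big)^{r+1}\Big)\right|.
$$
The implied constant is independent of $r$, so the error term is $o(1)$ uniformly in $r$. For large $M$, the first term inside the absolute value lies in $[1,2^r]$. Thus $u\mapsto k\varphi(n_0+u)$ satisfies (5).

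By (17), Lemma 7 applies and gives
$$
\sum_{M<m\le(1+\varepsilon)M}e\big(k\varphi(n_0+m)\big)=o(M).
$$
The modulus of this sum is unchanged if $\varphi$ is replaced by $g\cdot\infty-\varphi$. By Weyl's criterion, eventually $g\cdot\infty-\varphi(n)\in S$ for one of our integers $n$. For that $n$ we have $xh_{t(n)}\in\mathcal O$. ∎
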